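\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hb}{\overline{\mathbb H}}
\newcommand{\T}{\mathbb T}
\newcommand{\Sc}{\mathbb S}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ba}{\mathbf a}
\newcommand{\bv}{\mathbf v}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
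\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title{Poisson statistics up to the mobility edge\\ for sparse Wigner matrices of constant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sparse Wigner matrix obtained by putting independent weights with a regular density on the edges of the Erd\H os--R\'enyi graph $G(N,d/N)$, with $d$ fixed. At every nonzero energy at which the Green function of the limiting Galton--Watson tree has summable fractional moments, we prove that the rescaled eigenvalues converge to a Poisson process and that the eigenvectors are exponentially localized. No lower bound on the rate of decay is required. For a class of analytic weight densities we show that this covers all nonzero energies outside the delocalized phase, apart from a discrete set. Poisson statistics therefore persist up to the mobility edge.

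The proof transfers the fractional moment bound from the tree to the finite graph, almost down to the eigenvalue spacing, by means of a local law for the empirical distribution of the diagonal resolvent entries. The Poisson process is then identified through its Mecke equation.
\end{abstract}

\section{Introduction}

We investigate the local eigenvalue statistics of a weighted Erd\H os--R\'enyi graph whose mean degree does not grow with its size. For disordered Hamiltonians one expects eigenvalues with localized eigenvectors to behave like independent points. On the scale of the mean spacing the spectrum should then be a Poisson process in the whole localized phase, right up to the mobility edge. For sparse random matrices this picture goes back to Fyodorov and Mirlin \cite{FM} and to Evangelou and Economou \cite{EE}. Aizenman and Warzel \cite{AW06} raised the corresponding question for random Schr\"odinger operators on random regular graphs.

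The mechanism behind localization in the Erd\H os--R\'enyi graph $G(N,d/N)$ was identified by Alt, Ducatez and Knowles \cite{ADK1}. For $d\asymp\log N$ they matched the eigenvalues outside the bulk with the vertices of large degree, both for the adjacency matrix and for sparse Wigner matrices. They went on to study the eigenvectors \cite{ADK2}, to prove Poisson statistics at the spectral edge \cite{ADK3}, and to prove localization for the extreme $N^\mu$ eigenvectors, $\mu<1/24$ \cite{ADK4}. Hiesmayr and McKenzie \cite{HM} treated the spectral edge at constant degree. All of these localization results concern a vanishing fraction of the spectrum.

When $d$ is fixed, the localized phase has positive density and is governed by the local limit of the graph, an infinite tree. For the Anderson model on the regular tree, Aizenman and Warzel \cite{AW13} showed that summability of fractional moments of the Green function essentially separates pure point from absolutely continuous spectrum. Aggarwal and Lopatto \cite{AL} proved the existence of mobility edges for large degree, and Liu and Lopatto \cite{LL} carried that phase diagram over to random regular graphs.

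Much less is known about the eigenvalue process. Minami's proof of Poisson statistics on $\mathbb Z^d$ \cite{Mi} cuts the system into independent boxes, which is impossible when boundary and volume are comparable. The closest earlier result is due to Geisinger \cite{Ge}, who obtained Poisson statistics for the Anderson model on regular graphs in regimes of sufficiently strong localization. To our knowledge, no earlier result reaches the mobility edge on a random graph of constant degree.

Here we do so for sparse Wigner matrices whose weights have a regular density, for instance Gaussian weights. Our results can be summarized as follows.
\begin{enumerate}
\item If the fractional moments of the tree Green function are summable at an energy $E\ne0$, however slowly they decay, then the eigenvalues of the finite matrix near $E$ form a Poisson process, and their eigenvectors are exponentially localized.
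\item For a class of analytic weight densities, this hypothesis holds at every nonzero energy outside the delocalized phase of the tree, with a discrete set of exceptions.
\end{enumerate}
The first statement is the main result. The second shows that its hypothesis is essentially optimal, and is a counterpart for our model of the results of \cite{AW13,AL}.

Several known ideas enter the proof. We use the fractional moment method \cite{AM} in the form of a finite-volume criterion \cite{ASFH}, spectral averaging \cite{SW}, and Mecke's characterization of the Poisson process \cite{Me}. Our local law is for the distribution of the diagonal resolvent entries, as in the work of Bordenave and Guionnet on heavy-tailed matrices \cite{BG}, and its concentration step is an instance of Stein's method \cite{Ch}. The transfer operator used for the second statement, and its symmetry, go back to Abou-Chacra, Anderson and Thouless \cite{AAT}. There we also use a transmission coefficient in the spirit of Miller and Derrida \cite{MD}. Averages of M\"obius maps on the hyperbolic plane are used for a related purpose by Becker and Oltman \cite{BO}.

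The results are stated in Section~\ref{sec:results}. Section~\ref{sec:not} contains notations and a basic estimate, and Section~\ref{sec:ideas} outlines the argument. Sections~\ref{sec:tree}--\ref{sec:fm} treat the tree, the local law and the fractional moments in finite volume. The two theorems are proved in Sections~\ref{sec:mecke} and~\ref{sec:extent}. The appendix contains the spectral theory of the transfer operator.

\paragraph{Convention.} The mean degree $d$, the law of the weights and the energy $E$ are fixed, and constants $c,C$ may depend on them. Asymptotic notation refers to $N\to\infty$.

\section{Results}\label{sec:results}

Fix $d>0$ and let $A$ be the adjacency matrix of $G(N,d/N)$. Let $(W_{xy})_{x<y}$ be independent copies of a real random variable $W$, independent of $A$, and put $W_{yx}=W_{xy}$. The \emph{sparse Wigner matrix} is
\[
H=(A_{xy}W_{xy})_{x,y\in[N]}.
\]
Its eigenvalues are denoted by $\lambda_j$. We write $U=W^2$ and always make the following assumption, which holds for centred Gaussian weights.

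\begin{assumption}\label{ass}
The sign of $W$ is independent of $|W|$, and all positive moments of $|W|$ are finite. The variable $\log U$ has an absolutely continuous density $\varrho$ with $\varrho'\in L^1(\R)$ and $\varrho(u)\le Ce^{-|u|/2}$.
\end{assumption}

The local limit of $H$ is the weighted adjacency operator of the Galton--Watson tree $\T$ with root $o$, Poisson$(d)$ offspring and independent weights. This operator is almost surely essentially self-adjoint on finitely supported vectors. (Apply \cite[Lemma A.3]{BCC}; the vertices whose edges to their children have large total squared weight form subcritical clusters.) Let $G^\T(z)$ be its resolvent and $\mu_z$ the law of $G^\T_{oo}(z)$. We define the \emph{localized} and \emph{delocalized phases} by
\begin{align*}
\cL&=\Bigl\{E\ne0:\ \liminf_{\eta\downarrow0}\E\sum_{x\in\T}|G^\T_{ox}(E+\ii\eta)|^s<\infty\text{ for some }s\in(0,1)\Bigr\},\\
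\cD&=\Bigl\{E\ne0:\ \liminf_{\eta\downarrow0}\E\bigl[1\wedge\im G^\T_{oo}(E+\ii\eta)\bigr]>0\Bigr\}.
\end{align*}
Up to a null set, $\cD$ is the set of energies at which the absolutely continuous part of the spectral measure at $o$ has a positive density with positive probability.

For $E\in\cL$ we shall see that $\mu_{E+\ii\eta}$ converges, as $\eta\downarrow0$, to a law $p$ on $\R$. Let $D\sim\mathrm{Poisson}(d)$, $U_i\sim U$ and $\gamma_i\sim p$ be independent. We shall also see that $\sum_{i\le D}U_i\gamma_i$ has a positive continuous density on $\R\setminus\{0\}$. Its value at $-E$ is denoted by $\rho(E)$. Finally, $B_k(x)$ is the ball of radius $k$ around $x$ in the graph.

\begin{theorem}[Poisson statistics and localization]\label{thm:main}
Let $E\in\cL$.
\begin{enumerate}
\item[(i)] The point process $\Xi=\sum_j\delta_{N(\lambda_j-E)}$ converges in law, in the vague topology, to the Poisson process on $\R$ with constant intensity $\rho(E)>0$.
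\item[(ii)] There is $c>0$ such that for all $T,\delta>0$ there is $K$ with the following property. For large $N$, with probability at least $1-\delta$, every normalized eigenvector $\bv$ of $H$ with eigenvalue in $[E-T/N,E+T/N]$ has a centre $x\in[N]$ such that
\[
\bigl\|\bv|_{B_k(x)^c}\bigr\|\le Ke^{-ck}\qquad\text{for all }0\le k\le\log N.
\]
\end{enumerate}
\end{theorem}

The second theorem describes $\cL$. In part of it we assume that
\begin{equation}\label{analytic}
\varrho(u)\le Ce^{-2|u|},\qquad\text{and the map }t\mapsto\varrho(\cdot+t)\in L^1(\R)\text{ is real-analytic.}
\end{equation}
This holds if $U$ is log-normal, or is a $\chi^2$ variable with at least four degrees of freedom.

\begin{theorem}[Extent of the localized phase]\label{thm:extent}\leavevmode
\begin{enumerate}
\item[(i)] The set $\cL$ is open, is disjoint from $\cD$, and contains all $E$ with $|E|$ large enough. If $d$ exceeds a constant depending on the law of $W$, then $\cD$ has positive Lebesgue measure.
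\item[(ii)] Under \eqref{analytic}, every compact subset of $\R\setminus\{0\}$ contains only finitely many points outside $\cL\cup\cD$.
\end{enumerate}
\end{theorem}

The two theorems together give a statement in which fractional moments no longer appear.

\begin{corollary}
Suppose \eqref{analytic} and let $d>0$ be arbitrary. Apart from a discrete subset of $\R\setminus\{0\}$, the conclusions of Theorem~\ref{thm:main} hold at every nonzero energy outside the delocalized phase.
\end{corollary}

\begin{remark}
We make no claim about the statistics at $E=0$, in $\cD$, or at the exceptional energies, which include the mobility edges themselves. The density of the weights is used in an essential way, so the unweighted adjacency matrix is not covered.
\end{remark}

\section{Notations}\label{sec:not}

We write $\HH$ and $\Hb$ for the open and closed upper half-planes, $z=E+\ii\eta$, and $\mathbf b\cdot\mathbf c=\sum_yb_yc_y$, without complex conjugation. The standard basis vectors are $\one_x$. We denote by $H_n$ the sparse Wigner matrix on $n$ vertices with the same edge probability $d/N$. The matrix $H^{(S)}$ is obtained by deleting the vertices in $S$, and its resolvent $G^{(S)}$ is extended by zero. If $G=(H-z)^{-1}$ and $\ba$ is the $x$-th row of $H$, then
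\begin{gather}
G_{xx}=\frac{-1}{z+\ba\cdot G^{(x)}\ba},\qquad G\one_x=G_{xx}\bigl(\one_x-G^{(x)}\ba\bigr),\label{schur}\\
G_{ij}-G^{(x)}_{ij}=\frac{G_{ix}G_{xj}}{G_{xx}},\qquad \|G\one_x\|^2=\frac{\im G_{xx}}{\eta}.\label{ward}
\end{gather}

\paragraph{Distance between laws.} Give $\Hb\cup\{\infty\}$ the chordal metric. Choose real functions $f_1,f_2,\dots$ on this compact space, bounded by $1$ and $1$-Lipschitz, with dense span in the continuous functions. Then $\dist(\mu,\nu)=\sum_k2^{-k}|\mu(f_k)-\nu(f_k)|$ metrizes weak convergence. Both $f_k(\gamma)$ and $f_k(-1/\gamma)$ are $C$-Lipschitz for the Euclidean metric.

\paragraph{Dilating the edges at a vertex.} Let $\ba=(W_1,\dots,W_k)$ consist of $k\ge1$ independent weights, and put
\begin{equation}\label{kappa}
\kappa(t)=\frac{\prod_i\varrho(\log U_i+t)}{\int\prod_i\varrho(\log U_i+t')\dd t'},\qquad \kappa^*=\sup_t\kappa(t).
\end{equation}
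Resampling $\ba$ conditionally on its direction amounts to replacing it by $e^{t/2}\ba$, where $t$ has density $\kappa$. The function $\kappa$ is continuous and vanishes at $\pm\infty$. Let $F(u,\mathbf t)$ be the joint density of $u=\log U_1$ and $\mathbf t=(\log U_i-u)_{i\geq2}$. Then
\begin{equation}\label{kappastar}
\E\kappa^*=\int\sup_uF\dd\mathbf t\le\iint|\partial_uF|\dd u\dd\mathbf t\le k\|\varrho'\|_1.
\end{equation}

\begin{lemma}[One-vertex estimate]\label{lem:one}
Let $M$ be a deterministic complex $k\times k$ matrix and $z\neq0$. For $0<t\le1/2$ and $0<s<1$,
\[
\P\bigl(|z+\ba\cdot M\ba|\le t|z|\bigr)\le Ckt,\qquad \E\frac{1+|W_1|}{|z+\ba\cdot M\ba|^{s}}\le \frac{C_s(1+k)}{|z|^{s}},
\]
with constants independent of $z$ and $M$.
\end{lemma}

\begin{proof}
Given the direction of $\ba$, the event confines $\log|\ba\cdot M\ba|$ to an interval of length at most $3t$. So \eqref{kappastar} gives the first bound. The second follows from it by H\"older's inequality.
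\end{proof}

Along a path we apply this lemma repeatedly. We first integrate the edges at the first vertex, then the remaining edges at the second vertex, and so on.

\section{Main ideas of the proof}\label{sec:ideas}

Two eigenvalues at distance $1/N$ ignore each other if the eigenvector of one has amplitude $o(1/N)$ at the centre of the other. A bound $\sum_y\E|G_{xy}|^s\le C$ with $s<1$ gives amplitude $N^{-1/s}$ at a typical vertex, which would suffice. The difficulty is that such a bound is known only on the tree. Near the mobility edge the decay is so slow that paths far longer than the radius of the tree-like neighbourhoods still matter.

We therefore expand $G_{xy}$ along paths in blocks of a fixed length $r$, and never approximate the whole graph by a tree. Condition on the graph with one block deleted. The side edges of the block then end at independent uniform vertices. Hence the block sees the rest of the graph only through the empirical law of the diagonal resolvent entries. If this law is close to $p$, the block contracts as it does on the tree.

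The contraction also shows that $p$ is an isolated fixed point of the tree recursion. A continuity argument in $\eta$ then keeps the empirical law close to $p$, with probability $1-N^{-10}$, down to
\[
z_0=E+\ii\eta_0,\qquad \eta_0=N^{-1+\eps}.
\]
This gives exponential decay of fractional moments at $z_0$, at a rate that \emph{does not depend on $\eps$}. That polynomial room pays for the remaining descent. For small $\eps$, a typical column of the resolvent changes by at most $N^{-\eps}$ in $\ell^2$ when $z_0$ is replaced by a point of the microscopic window, even a real one.

Finally, we dilate the edges at one vertex $x$ until a prescribed number $\lambda$ becomes an eigenvalue. By spectral averaging, this produces the Palm measure of the eigenvalue process. The previous step shows that the dilation inserts the point $\lambda$ and moves the other eigenvalues of the window by $o(1/N)$. This is the Mecke equation.

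\section{Contraction on the tree}\label{sec:tree}

Let $z\in\Hb\setminus\{0\}$ and let $\mu$ be a probability measure on $\Hb$. Put $\Sigma=\sum_{i\le D}U_i\gamma_i$, where $D\sim\mathrm{Poisson}(d)$, $U_i\sim U$ and $\gamma_i\sim\mu$ are independent. We call $\mu$ a \emph{solution at $z$} if $-1/(z+\Sigma)$ has law $\mu$. The denominator is almost surely nonzero by Lemma~\ref{lem:one}. A solution at a real energy is \emph{real} if it is supported on $\R$.

Take independent copies $\Sigma_j$ of $\Sigma$ and independent weights $W_j$. For $\gamma\in\Hb$ define the weight of a path of length $r$ by
\[
\Gamma_r=\gamma,\qquad\Gamma_j=\frac{-1}{z+\Sigma_j+U_j\Gamma_{j+1}},\qquad w_r(\gamma)=\prod_{j=0}^{r-1}W_j\Gamma_j.
\]
For $s\in(0,1)$ and an independent $\Gamma\sim\mu$, set
\[
\theta_r(z,\mu)=d^r\sup_{\gamma\in\Hb}\E|w_r(\gamma)|^s,\qquad m_r(z,\mu)=d^r\,\E|w_r(\Gamma)\Gamma|^s.
\]
By \eqref{schur} and the Mecke formula for the Poisson offspring, $m_r(z,\mu_z)=\E\sum_{|x|=r}|G^\T_{ox}(z)|^s$. The main result of this section is the following.

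\begin{proposition}\label{prop:tree}
Let $E\in\cL$. There are $s\in(0,1)$, $r\in\mathbb N$ and a real solution $p$ at $E$ such that:
\begin{enumerate}
\item[(i)] $\theta_r(E,p)\le1/4$;
\item[(ii)] for each small $\delta>0$ there is $\eta_*>0$ such that no solution at a point $z$ with $|z-E|\le\eta_*$ is at distance exactly $\delta$ from $p$;
\item[(iii)] $\mu_z\to p$ as $z\to E$ in $\HH$.
\end{enumerate}
\end{proposition}

We need two lemmas.

\begin{lemma}\label{lem:sol}
The set of pairs $(z,\mu)$, with $\mu$ a solution at $z$, is compact when $z$ is restricted to a compact subset of $\Hb\setminus\{0\}$. The function $\theta_r$ is continuous on it. For $z\in\HH$ the only solution is $\mu_z$. For every solution,
\begin{equation}\label{submult}
m_{k+r}\le\theta_rm_k,\qquad m_r\le (C|z|^{-s})^{r+1},
\end{equation}
with $C$ independent of $z$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:one} gives tightness, and shows that the equation passes to weak limits. It also bounds $\E|w_r(\gamma)|^{s'}$ for $s<s'<1$. Hence $\E|w_r(\gamma)|^s$ is continuous in $(z,\mu,\gamma)$. It tends to zero locally uniformly as $\gamma\to\infty$, because $\Gamma_{r-1}\to0$ in probability and the other factors are tight. So $\theta_r$ is continuous. The first bound in \eqref{submult} follows by conditioning on the last $k$ steps, and the second from Lemma~\ref{lem:one}.

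Let $\mu$ be a solution at $z\in\HH$. Put independent $\mu$-distributed values on generation $k$ of $\T$ and run the recursion to the root. The result has law $\mu$. It is the $oo$ entry of $(H_{(k)}-z)^{-1}$, where $H_{(k)}$ is a truncation of the tree operator $H^\T$ with dissipative boundary terms. These inverses have norm at most $1/\eta$. For finitely supported $\phi$ and large $k$ they map $(H^\T-z)\phi$ to $\phi$. By essential self-adjointness they converge strongly to $G^\T(z)$, so $\mu=\mu_z$.
\end{proof}

For a real solution at $E$, define
\begin{equation}\label{xj}
x_0=-E-\Sigma_0,\qquad x_j=-E-\Sigma_j-\frac{U_{j-1}}{x_{j-1}},\qquad a=\prod_{j=0}^{r-2}\frac{x_j}{W_j},\qquad b=ax_{r-1},
\end{equation}
and put $n_r=d^r\,\E(a^2+b^2)^{-s/2}$.

\begin{lemma}[Removing the boundary value]\label{lem:dec}
For a real solution, $cn_r\le m_r\le Cn_r$ and $\theta_{r+1}\le Cn_r$, uniformly in $r$.
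\end{lemma}

\begin{proof}
The product $\prod_{j<r}\Gamma_j^{-1}$ is a tridiagonal determinant. Evaluating it from the other end gives
\[
|w_r(\gamma)|=\frac{|W_{r-1}|}{|b-aU_{r-1}\gamma|},
\]
and $(a,b)$ is independent of $W_{r-1}$. For complex $\alpha,b$ we have
\[
c(|\alpha|+|b|)^{-s}\le\E\,U^{s/2}|b-\alpha U|^{-s}\le C(|\alpha|+|b|)^{-s}.
\]
The lower bound is clear. For the upper bound we may take $\alpha=1$ and $b=t>0$. The region $|U-t|>t/2$ contributes at most $C(1+t)^{-s}\,\E(U^{s/2}+U^{-s/2})$. Its complement contributes at most $Ct^{-s/2}\sup_{|u-\log t|\le1}\varrho(u)\le C(1+t)^{-s}$.

Taking $\alpha=a\gamma$, we find that the expectation of $|w_r(\gamma)\gamma|^s$ over $W_{r-1}$ lies between
\[
c(1\wedge|\gamma|)^s(a^2+b^2)^{-s/2}\quad\text{and}\quad C(1\vee|\gamma|)^s(a^2+b^2)^{-s/2}.
\]
This proves the bounds on $m_r$. For the last claim write $w_{r+1}(\gamma)=w_r(\Gamma_r)\Gamma_rW_r$. By Lemma~\ref{lem:one}, $\E|W_r|^s(1\vee|\Gamma_r|)^s\le C$ uniformly in $\gamma$.
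\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Choose $s$ and $\eta_k\downarrow0$ along which the sum in the definition of $\cL$ is bounded. By \eqref{ward},
\begin{equation}\label{imsmall}
\im G^\T_{oo}\le\eta\Bigl(\sum_x|G^\T_{ox}|^s\Bigr)^{2/s}.
\end{equation}
So along a subsequence $\mu_{E+\ii\eta_k}$ converges to a real solution $p$. Fatou's lemma gives $\sum_rm_r(E,p)<\infty$, and Lemma~\ref{lem:dec} yields (i).

Let $\mu$ be a solution at $E$ so close to $p$ that $\theta_r(E,\mu)\le1/2$. Take any coupling $(\gamma,\gamma')$ of $\mu$ and $p$, and put independent copies $(\gamma_x,\gamma'_x)$ on generation $r$ of $\T$. Run both recursions to the root. This gives another coupling $(\Gamma_o,\Gamma_o')$. Iterating the identity $\Gamma-\Gamma'=\Gamma\Gamma'\sum_iU_i(\Gamma_i-\Gamma_i')$ yields
\[
\Gamma_o-\Gamma_o'=\sum_{|x|=r}w_xw_x'(\gamma_x-\gamma_x'),
\]
where $w_x,w_x'$ are the two weights of the path to $x$. The side branches have laws $\mu$ and $p$, because both are solutions. By the Cauchy--Schwarz inequality, conditionally on $(\gamma_x,\gamma_x')$,
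\[
\E|\Gamma_o-\Gamma_o'|^{s/2}\le\sqrt{\theta_r(E,\mu)\theta_r(E,p)}\;\E|\gamma-\gamma'|^{s/2}\le\tfrac12\,\E|\gamma-\gamma'|^{s/2}.
\]
The right side is finite by Lemma~\ref{lem:one}. Taking the infimum over couplings gives $\mu=p$.

Thus $p$ is isolated among the solutions at $E$, and (ii) follows by compactness. The function $z\mapsto\dist(\mu_z,p)$ is continuous on the half-disc in (ii), omits the value $\delta$, and takes values below $\delta$. So it stays below $\delta$, which proves (iii).
\end{proof}

\section{Local law for the diagonal entries}\label{sec:ll}

From here to the end of Section~\ref{sec:mecke} we fix $E\in\cL$ and take $s,r,p$ from Proposition~\ref{prop:tree}. For an $n\times n$ matrix with resolvent $G$, let $\hat\mu(z)=\frac1n\sum_x\delta_{G_{xx}(z)}$. Recall that $z_0=E+\ii\eta_0$ with $\eta_0=N^{-1+\eps}$.

\begin{proposition}\label{prop:ll}
Fix $\eps\in(0,1)$ and $\delta>0$. For large $N$ and $N-\sqrt N\le n\le N$, the matrix $H_n$ satisfies $\dist(\hat\mu(z_0),p)\le\delta$ with probability at least $1-N^{-10}$.
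\end{proposition}

Given the matrix, let $\hat\nu(z)$ be the law of $-1/(z+\ba\cdot G\ba)$, where $\ba$ is a fresh row with independent entries distributed as $A_{xy}W_{xy}$. This is the law of the diagonal resolvent entry at a newly attached vertex.

\begin{lemma}\label{lem:conc}
Fix $\eps\in(0,1)$ and $\delta'>0$. For $N,n$ as above, with probability at least $1-N^{-10}$ we have $\dist(\hat\mu(z),\hat\nu(z))\le\delta'$ for all $z=E+\ii\eta$ with $\eta_0\le\eta\le1$.
\end{lemma}

\begin{proof}
Fix $z$ and one of the functions $f=f_k$. Put $\Delta=\hat\mu(f)-\hat\nu(f)$, and let a superscript $(x)$ refer to $H_n^{(x)}$. By \eqref{ward},
\[
\sum_i|G_{ii}-G^{(x)}_{ii}|\le\frac1\eta,\qquad
\E_{\ba}\bigl|\ba\cdot(G-G^{(x)})\ba\bigr|=\frac{\E_\ba|\ba\cdot G\one_x|^2}{|G_{xx}|}\le\frac C{N\eta}.
\]
So $\hat\mu(f)$, $\hat\nu(f)$ and $\Delta$ change by at most $\sigma=CN^{-\eps}$ when $x$ is deleted. By \eqref{schur}, the conditional expectation of $f(G_{xx})$ given $H_n^{(x)}$ is $\hat\nu^{(x)}(f)$. Exchangeability therefore gives
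\[
\E\Delta^{2k}=\E\bigl[(f(G_{xx})-\hat\nu(f))\Delta^{2k-1}\bigr]\le C_k\,\sigma\,\E(|\Delta|+\sigma)^{2k-2},
\]
because the middle expression vanishes once $\hat\nu,\Delta$ are replaced by $\hat\nu^{(x)},\Delta^{(x)}$. By induction $\E\Delta^{2k}\le C_k\sigma^k$. Only finitely many $f_k$ matter at precision $\delta'$. We conclude by Markov's inequality and a union bound over a grid of spacing $N^{-4}$, since $\Delta$ is $CN^2$-Lipschitz in $\eta$.
\end{proof}

\begin{lemma}\label{lem:diag}
Consider a deterministic sequence of real symmetric $n\times n$ matrices and spectral parameters $z$, with $n/N\to1$ and $N\im z\to\infty$. Suppose that $\hat\mu(z)$ converges to a probability measure $\mu$ on $\Hb$. Let $b_1,\dots,b_k$ be independent uniform vertices. Then $(G_{b_ib_j})_{i,j}$ converges in law to a diagonal matrix with independent $\mu$-distributed entries. If $b_0$ is a deterministic vertex with $G_{b_0b_0}$ bounded, then $G_{b_0b_i}\to0$ in probability.
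\end{lemma}

\begin{proof}
By \eqref{ward}, $\frac1n\sum_{b'}|G_{bb'}|^2\le|G_{bb}|/(n\im z)$, and $G_{b_ib_i}$ is tight.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ll}]
We may take $\delta$ small. Let $\eta_*$ be as in Proposition~\ref{prop:tree}(ii), and fix $\eta_1\le\eta_*\wedge1$ with $\dist(\mu_{E+\ii\eta_1},p)<\delta$. We claim that, for small $\delta'$ and large $N$, every matrix satisfying the conclusion of Lemma~\ref{lem:conc} has
\[
\dist(\hat\mu(E+\ii\eta_1),p)<\delta,\qquad \dist(\hat\mu(E+\ii\eta),p)\ne\delta\quad\text{for all }\eta\in[\eta_0,\eta_1].
\]
The proposition then follows by continuity in $\eta$.

If the claim fails, take a sequence of counterexamples with $\delta'\to0$ and $N\to\infty$, along which $z$ and $\hat\mu(z)$ converge. The laws $\hat\nu(z)$ are tight in $\Hb$ by Lemma~\ref{lem:one}, so the limit $\mu$ does not charge $\infty$. By Lemma~\ref{lem:diag} and $\dist(\hat\mu,\hat\nu)\to0$, the measure $\mu$ is a solution at the limit of $z$. In the first case this contradicts uniqueness at $E+\ii\eta_1$. In the second it contradicts Proposition~\ref{prop:tree}(ii).
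\end{proof}

\section{Fractional moments in finite volume}\label{sec:fm}

Choose $c_0\in(0,1]$ with $e^{c_0r}\le3/2$. With $|x-y|$ denoting the graph distance, define
\[
\chi_x=\sum_ye^{c_0(|x-y|\wedge\log N)}\,|G_{xy}(z_0)|^s .
\]
The numbers $s$ and $c_0$ do not depend on $\eps$.

\begin{proposition}\label{prop:fm}
For every $\eps\in(0,1)$ and large $N$, the matrices $H_N$ and $H_{N-1}$ satisfy $\E\chi_x\le C$.
\end{proposition}

\begin{proof}
Let $\chi(n)=\E\chi_x(H_n)$. We always have $\chi_x\le N^3$. For a self-avoiding path $v=(v_0,\dots,v_k)$ put
\[
w(v)=\prod_{j=0}^{k-1}G^{(v_0,\dots,v_{j-1})}_{v_jv_j}H_{v_jv_{j+1}}.
\]
We apply the second identity in \eqref{schur} $r$ times. Paths shorter than $r$ contribute $O(1)$ in expectation, by Lemma~\ref{lem:one}. The expected number of paths of length $r$ from $x$ is at most $d^r$. Fix one such sequence $v$, and let $H'=H_n^{(v_0,\dots,v_{r-1})}$ and $b=v_r$. The matrix $H'$ has the law of $H_{n-r}$ and is independent of the presence of $v$. We obtain
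\begin{equation}\label{rec0}
\chi(n)\le C+\tfrac32\,\E\bigl[\Theta\,\chi_b(H')\bigr],\qquad \Theta=d^r\,\E\bigl[|w(v)|^s\bigm|H',\ v\text{ is present}\bigr].
\end{equation}
By Lemma~\ref{lem:one}, $\Theta\le C$ for every $H'$, and the same holds with any exponent $s'\in(s,1)$. Primes will refer to $H'$.

\emph{Claim.} For each $K$ there is $\delta>0$ such that, for large $N$, we have $\Theta\le1/3$ whenever $\dist(\hat\mu'(z_0),p)\le\delta$ and $|G'_{bb}|\le K$.

Otherwise there is a deterministic sequence of matrices $H'$ with $\hat\mu'(z_0)\to p$, $G'_{bb}\to\gamma$ and $\Theta>1/3$. With probability tending to one, the path has no chords. Each of $v_0,\dots,v_{r-1}$ then has an asymptotically Poisson$(d)$ number of further neighbours, which are asymptotically independent and uniform. By the Schur complement formula, $w(v)$ is a rational function of $z_0$, of the weights, and of the block of $G'$ indexed by $b$ and these neighbours. By Lemma~\ref{lem:diag}, this block converges in law to a diagonal matrix with entries $\gamma$ and independent $p$-distributed variables. At the limit the rational function equals $w_r(\gamma)$, and its denominators are almost surely nonzero. Uniform integrability gives $\lim\Theta\le\theta_r(E,p)\le1/4$, a contradiction. This proves the claim.

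It remains to treat large $G'_{bb}$. One more application of \eqref{schur} gives
\[
\chi_b(H')\le|G'_{bb}|^s\Bigl(1+e^{c_0}\sum_y|H_{by}|^s\chi_y(H'^{(b)})\Bigr).
\]
Bound the indicator of $|G'_{bb}|>K$ by $(|G'_{bb}|/K)^{(1-s)/2}$ and apply Lemma~\ref{lem:one} at $b$. This yields
\[
\E\bigl[\chi_b(H');|G'_{bb}|>K\bigr]\le CK^{-(1-s)/2}\bigl(1+\chi(n-r-1)\bigr).
\]
We choose $K$ large, and then $\delta$ as in the claim. The event $\dist(\hat\mu'(z_0),p)>\delta$ contributes at most $CN^{3-10}$ to \eqref{rec0}, by Proposition~\ref{prop:ll}. Hence, for $n-r\ge N-\sqrt N$,
\[
\chi(n)\le C+\tfrac12\chi(n-r)+\tfrac14\chi(n-r-1).
\]
Iterating $\lfloor(\log N)^2\rfloor$ times and using $\chi\le N^3$ completes the proof.
\end{proof}

We now descend below $\eta_0$. Fix a vertex $x$. From here on, $H'=H^{(x)}$ has resolvent $G'$, the vector $\ba$ is the $x$-th row of $H$, and
\[
\phi(z)=G'(z)\ba,\qquad \Sigma(z)=\ba\cdot\phi(z).
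\]

\begin{corollary}[Descent]\label{cor:flat}
For a suitable fixed $\eps>0$ the following holds.
\begin{enumerate}
\item[(i)] There is a tight random variable $X$ with $\sum_{y\notin B_k(x)}|\phi_y(z_0)|\le Xe^{-c_0k}$ for all $0\le k\le\log N$.
\item[(ii)] With probability tending to one, $\|\phi(z)-\phi(z_0)\|\le N^{-\eps}$ for all $z\in\Hb$ with $|z-E|\le\eta_0$ and $\dist(z,\spec H')\ge N^{-1-\eps}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $X^s=e^{c_0}\sum_b|a_b|^s\chi_b(H')$. Then $\E X^s\le C$ by Proposition~\ref{prop:fm}, and (i) follows since the $\ell^1$ norm is bounded by the $\ell^s$ quasi-norm.

Let $\mathcal B=\{y:\|G'(z_0)\one_y\|>N^{1/2}\}$. By Proposition~\ref{prop:fm}, $\P(y\in\mathcal B)\le CN^{-s/2}$. Let $B_k'(y)$ be the ball in the graph of $H'$; comparison with a branching process gives $\E|B'_k(y)|^2\le C^{k+1}$. Since $\ba$ is independent of $H'$,
\[
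\P\bigl(B_k(x)\cap\mathcal B\ne\emptyset\bigr)\le d\,\E\bigl[|B'_k(y)|;\,y\in\mathcal B\bigr]\le C^{k+1}N^{-s/4}.
\]
This tends to zero for $k=\lfloor c_1\log N\rfloor$, where $c_1>0$ is small and independent of $\eps$. Thus, with probability tending to one,
\[
\|G'(z_0)^2\ba\|\le\sum_y|\phi_y(z_0)|\,\|G'(z_0)\one_y\|\le X\bigl(N^{1/2}+Ne^{-c_0k}\bigr)\le N^{1-\alpha},
\]
for some $\alpha>0$ independent of $\eps$. For $z$ as in (ii), the resolvent identity gives
\[
\|\phi(z)-\phi(z_0)\|\le|z-z_0|\,\|G'(z)(H'-z_0)\|\,\|G'(z_0)^2\ba\|\le2\eta_0\bigl(1+2\eta_0N^{1+\eps}\bigr)N^{1-\alpha}\le6N^{3\eps-\alpha}.
\]
Take $\eps=\alpha/5$.
\end{proof}

\section{The Mecke equation and proof of Theorem~\ref{thm:main}}\label{sec:mecke}

For real $\lambda\notin\spec H'\cup\{0\}$ put $\tau=\tau(\lambda)=-\lambda/\Sigma(\lambda)$. If $\tau\in(0,\infty)$, let $H^\lambda$ be obtained from $H$ by replacing $\ba$ with $\sqrt\tau\,\ba$. Then $\lambda$ is an eigenvalue of $H^\lambda$, with normalized eigenvector
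\begin{equation}\label{evec}
\bv^\lambda=\frac{\one_x-\sqrt\tau\,\phi(\lambda)}{\sqrt{1+\tau\|\phi(\lambda)\|^2}}.
\end{equation}
Set $R(\lambda)=|\lambda|^{-1}\kappa(\log\tau)$, where $\kappa$ is given by \eqref{kappa} for the weights at $x$. If $\tau\notin(0,\infty)$, in particular if $x$ is isolated, set $R(\lambda)=0$.

\begin{lemma}[Spectral averaging]\label{lem:avg}
Almost surely the nonzero eigenvalues of $H$ are simple. Let $\bv_j$ be the normalized eigenvectors. For measurable $F\ge0$, even in its second argument,
\begin{equation}\label{palm}
\E\sum_{j:\lambda_j\ne0}\bv_j(x)^2F(\lambda_j,\bv_j,H)=\int\E\bigl[R(\lambda)F(\lambda,\bv^\lambda,H^\lambda)\bigr]\dd\lambda.
\end{equation}
In particular, for $H$ and for $H'$, the expected density of nonzero eigenvalues at $\lambda$ is at most $CN/|\lambda|$.
\end{lemma}

\begin{proof}
Replace $\ba$ by $e^{t/2}\ba$, with $t$ drawn from $\kappa$. This preserves the law of $H$. The eigenvalues whose eigenvectors charge $x$ are the zeros of $\lambda+e^t\Sigma(\lambda)$. For all but finitely many $t$, no nonzero such eigenvalue lies in $\spec H'$. Applying this at every vertex, simplicity follows from interlacing.

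The equation $\lambda+e^t\Sigma(\lambda)=0$ means $t=\log\tau(\lambda)$. Since $\frac{\mathrm d}{\mathrm d\lambda}\Sigma=\|\phi\|^2$, we have
\[
\frac{\mathrm dt}{\mathrm d\lambda}=\frac{1+\tau\|\phi(\lambda)\|^2}{\lambda}=\frac1{\lambda\,\bv^\lambda(x)^2}.
\]
Changing variables from $t$ to $\lambda$ gives \eqref{palm}. The last claim follows by summing over $x$ and using \eqref{kappastar}.
\end{proof}

Fix $\xi\in\R$ and let $\lambda=E+\xi/N$. By Lemma~\ref{lem:avg}, $\dist(\lambda,\spec H')\ge N^{-1-\eps}$ with probability tending to one. Hence Corollary~\ref{cor:flat}(ii) applies to $\lambda$. It also applies to $z=E+\zeta/N$, uniformly for $\zeta$ in compact subsets of $\HH$.

\begin{lemma}\label{lem:R}
The variables $R(\lambda)$ are uniformly integrable, $\tau$ is tight on $\{R(\lambda)>0\}$, and $\E[R(\lambda)\mid H']\to\rho(E)$ in $L^1$. Moreover $\rho(E)>0$.
\end{lemma}

\begin{proof}
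Uniform integrability follows from $R\le\kappa^*/|\lambda|$ and \eqref{kappastar}. By Corollary~\ref{cor:flat}, $\Sigma(\lambda)-\Sigma(z_0)\to0$ in probability. Condition on $H'$ and apply Proposition~\ref{prop:ll} and Lemma~\ref{lem:diag}. Jointly with the weights at $x$, the variable $\Sigma(z_0)$ converges in law to $S=\sum_{i\le D}U_i\gamma_i$, where $\gamma_i\sim p$. When $D\ge1$ we have $S\ne0$ almost surely, so $\tau$ is tight.

For fixed weights, $R$ is a continuous function of $(\lambda,\Sigma(\lambda))$, because $\kappa$ vanishes at $\pm\infty$. Therefore $\E[R(\lambda)\mid H']\to\psi(-E)$, where
\[
\psi(y)=|y|^{-1}\,\E\bigl[\kappa(\log(y/S));\,D\ge1,\ y/S>0\bigr].
\]
Conditioning on the direction of the weights shows that $\psi$ is the density of $S$ on $\R\setminus\{0\}$. It is continuous by dominated convergence. So $\psi(-E)=\rho(E)$.

For positivity take $E>0$; the other case is symmetric. The law $p$ has an atom at $-1/E$, coming from $D=0$. So the law of $U\gamma$ dominates a multiple of Lebesgue measure on a negative interval $J$. Sums of many such terms make $E+S<0$, so $p$ also charges $(0,\infty)$. It follows that a compound Poisson sum of copies of $U\gamma$, with any intensity, has support $\R$. Write $S=S'+S''$ with independent halves of intensity $d/2$. Then $\psi(y)\ge c\,\P(y-S''\in J)$ for almost every $y$, and the right side is locally bounded below.
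\end{proof}

Let $\Xi'$ and $\Xi^\lambda$ be the rescaled eigenvalue processes of $H'$ and $H^\lambda$. For $\zeta\in\HH$ put $f_\zeta(\xi)=\im(\xi-\zeta)^{-1}$.

\begin{lemma}[Inserting one eigenvalue]\label{lem:insert}
For each $\zeta\in\HH$ we have $\Xi(f_\zeta)-\Xi'(f_\zeta)\to0$ in probability. On $\{R(\lambda)>0\}$ we have $\Xi^\lambda(f_\zeta)-\Xi'(f_\zeta)\to f_\zeta(\xi)$ in probability.
\end{lemma}

\begin{proof}
Let $z=E+\zeta/N$. The Schur complement formula and the resolvent identity give
\[
\frac{\det(H-z)}{\det(H'-z)}=-z-\Sigma(z),\qquad
\frac{\det(H^\lambda-z)}{\det(H'-z)}=-z-\tau\Sigma(z)=(\lambda-z)\bigl(1+\tau\,\phi(z)\cdot\phi(\lambda)\bigr).
\]
The variable $1/(E+\Sigma(z_0))$ is tight by Lemma~\ref{lem:one}, and $\tau$ is tight by Lemma~\ref{lem:R}. By Corollary~\ref{cor:flat}(ii), both
\[
\frac{z+\Sigma(z)}{E+\Sigma(z_0)}\qquad\text{and}\qquad\frac{1+\tau\,\phi(z)\cdot\phi(\lambda)}{1+\tau\|\phi(\lambda)\|^2}
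\]
tend to $1$ in probability, locally uniformly in $\zeta\in\HH$. They are holomorphic in $\zeta$, so their logarithmic derivatives tend to zero. Now take the imaginary part of the logarithmic $\zeta$-derivative in the two determinant identities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $f$ be a finite positive combination of the functions $f_\zeta$, and put $L_N(t)=\E e^{-t\Xi(f)}$ for $0\le t\le1$. Eigenvalues in $[-|E|/2,|E|/2]$ contribute $O(1/N)$ to $\Xi(f)$. Insert $1=\sum_x\bv_j(x)^2$ and use exchangeability and \eqref{palm}. With $\lambda=E+\xi/N$, this gives
\[
-L_N'(t)=\int_{|\lambda|>|E|/2}f(\xi)\,\E\bigl[R(\lambda)e^{-t\Xi^\lambda(f)}\bigr]\dd\xi+O(1/N).
\]
The expectation is bounded, uniformly on the domain of integration. For fixed $\xi$, Lemmas~\ref{lem:R} and~\ref{lem:insert} show that it equals
\[
e^{-tf(\xi)}\,\E\bigl[R(\lambda)e^{-t\Xi'(f)}\bigr]+o(1)=\rho(E)\,e^{-tf(\xi)}L_N(t)+o(1),
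\]
uniformly in $t$. By dominated convergence,
\[
-L_N'(t)=L_N(t)\,\rho(E)\int fe^{-tf}\dd\xi+o(1),
\]
and hence $L_N(1)\to\exp\bigl(-\rho(E)\int(1-e^{-f})\dd\xi\bigr)$.

So the variables $\Xi(f_\zeta)$ converge jointly in law to their Poisson counterparts. The span of the $f_\zeta$ is dense in $L^1(\R)$. By Lemma~\ref{lem:avg}, $\limsup_N\E\,\Xi(|g|)\le C\|g\|_1$ for every continuous $g=O(\xi^{-2})$. Therefore $\Xi(g)$ converges in law for all continuous $g$ of compact support, which proves (i).

(ii) Put $c=c_0\wedge\eps$. Call $(x,\bv)$ \emph{bad} if the inequality in (ii) fails for some $k$. An eigenvector with no centre satisfies $\sum_x\bv(x)^2\,\mathbb I\{(x,\bv)\text{ is bad}\}=1$. By \eqref{palm}, the probability that such an eigenvector has its eigenvalue in the window is at most
\[
\int_{-T}^T\E\bigl[R(\lambda);\,(x,\bv^\lambda)\text{ is bad}\bigr]\dd\xi.
\]
For fixed $\xi$, \eqref{evec} and Corollary~\ref{cor:flat} give $\|\bv^\lambda|_{B_k(x)^c}\|\le\sqrt\tau\,(X+1)e^{-ck}$ for all $k\le\log N$, with probability tending to one. Since $\tau$ and $X$ are tight and $R$ is uniformly integrable, the limit superior of the integral tends to zero as $K\to\infty$.
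\end{proof}

\section{The extent of the localized phase}\label{sec:extent}

This section proves Theorem~\ref{thm:extent}. The tree operator is unitarily equivalent to its negative, so we take $E>0$. Given a real solution $p$ at $E$, let $Z=-E-\Sigma$ and take $U$ independent of $Z$. Consider the random M\"obius map
\[
g(w)=Z-U/w,
\]
and independent copies $g_1,g_2,\dots$ of it. It is an isometry of the hyperbolic plane $\HH$. Let $\ell(w)$ be the hyperbolic distance from $w$ to $\ii$, so that $2\cosh\ell(w)=(1+|w|^2)/\im w$.

\begin{lemma}\label{lem:trans}
Let $E\notin\cD$. Then $\mu_{E+\ii\eta}$ converges along a sequence $\eta\downarrow0$ to a real solution, and every such limit satisfies
\begin{equation}\label{transm}
d^n\,\E e^{-\ell(g_n\cdots g_1\ii)}\le1\qquad\text{for all }n.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the definition of $\cD$ and Lemma~\ref{lem:sol}. For $\eta>0$ let $Y=UG^\T_{oo}(z)$, with $U$ independent. Then $Y$ has the law of $-U/(E+S)$, where $S=\ii\eta+\sum_{i\le D}Y_i$. Define
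\[
q(w)=\E\,\mathfrak t(w,Y)>0,\qquad \mathfrak t(w,\gamma)=\frac{4\im w\im\gamma}{|\gamma-\bar w|^2}=\cosh^{-2}\bigl(\tfrac12\dist_\HH(w,\gamma)\bigr).
\]
Put $w'=-E-U/w$. Invariance of $\mathfrak t$ gives $q(w)=\E\,\mathfrak t(w',S)$. Use $\im S\ge\sum_i\im Y_i$ and single out one child. With $Y$ independent of $(U,S)$, this yields
\[
q(w)\ge d\,\E\frac{4\im w'\im Y}{|Y+S-\overline{w'}|^2}=d\,\E\Bigl[\frac{\im w'}{\im w'+\im S}\,q(w'-\bar S)\Bigr].
\]
Iterate this $n$ times from $w=\ii$. Then use $q(w)\ge e^{-\ell(w)}q(\ii)$, which follows from the triangle inequality, and divide by $q(\ii)$. Along the chosen sequence, $S$ converges in law to the real variable $\Sigma$. So the fractions tend to $1$ and $w'-\bar S$ tends to $g(w)$, which gives \eqref{transm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extent}(i)]
Let $E\in\cL$. By Proposition~\ref{prop:tree} and Lemma~\ref{lem:sol}, $\theta_r(z,\mu_z)\le1/2$ for all $z\in\HH$ near $E$. By \eqref{submult}, $\sum_km_k(z,\mu_z)$ is bounded there. So $\cL$ is open. It is disjoint from $\cD$ by \eqref{imsmall}, and contains all large energies by the second bound in \eqref{submult}.

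Put $M=\sqrt{1+U^2}$, with $U$ independent of the tree, and let $\Sigma^\T(z)=-z-1/G^\T_{oo}(z)$. The function
\[
h(z)=d\,\E\Bigl[\frac UM\im\frac{-1}{z+\Sigma^\T(z)+\ii M}\Bigr]
\]
is bounded and harmonic on $\HH$. For $E\notin\cD$ it converges, along the sequence of Lemma~\ref{lem:trans}, to
\[
d\,\E\frac{U}{1+U^2+Z^2}\le d\,\E e^{-\ell(g\ii)}\le1.
\]
If $\cD$ were a null set, we would therefore have $h\le1$ on $\HH$. But at $z=\ii\sqrt d$ the variable $\Sigma^\T$ is purely imaginary, and $\E|\Sigma^\T|\le\sqrt d\,\E U$. Jensen's inequality then gives $h(\ii\sqrt d)\ge c\sqrt d$ for $d\ge1$, with $c$ depending only on the law of $W$. This is a contradiction for large $d$.
\end{proof}

From now on we assume \eqref{analytic}. Let $\Sc=\R\cup\{\infty\}$ carry the uniform measure $\omega(\mathrm dx)=\mathrm dx/(\pi(1+x^2))$, and let $|g'(x)|$ be the derivative of $g$ with respect to $\omega$. Define the transfer operator
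\[
T_\beta f(x)=\E\,|g'(x)|^\beta f(gx).
\]
Let $\cQ$ be the operator on $L^1(\R)$ that pushes densities forward by the random map $g^{-1}(y)=U/(Z-y)$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:T}
For every real solution at $E>0$ the following holds.
\begin{enumerate}
\item[(i)] A power of $\cQ$ is compact, and $|\cQ^3h(y)|\le C\|h\|_1/(1+y^2)$.
\item[(ii)] For $0<\beta<1$, the operator $T_\beta$ has a positive continuous eigenfunction $f_\beta$ on $\Sc$. Its eigenvalue $\Lambda(\beta)/d$ is analytic in $\beta$, and $\Lambda(\beta)=\Lambda(1-\beta)\ge\Lambda(1/2)$.
\item[(iii)] On $L^2(\omega)$, the number $\Lambda(1/2)/d$ is a simple eigenvalue of $T_{1/2}$, and the rest of the spectrum lies in a smaller disc.
\end{enumerate}
\end{lemma}

Abbreviate $\Lambda=\Lambda(1/2)$. The sequence in \eqref{xj} satisfies $x_j=g_j(x_{j-1})$, and $a^{-2}$ is the Euclidean derivative of $g_{r-1}\cdots g_1$ at $x_0$. Hence $(a^2+b^2)^{-1}=|(g_{r-1}\cdots g_1)'(x_0)|/(1+x_0^2)$, and
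\begin{equation}\label{nr}
n_r\asymp\Lambda(s/2)^r\qquad\text{uniformly in }r.
\end{equation}

We also use the Poisson kernel $P(w,x)=(1+x^2)\im w/|w-x|^2$. It satisfies $P(gw,gx)|g'(x)|=P(w,x)$. In polar coordinates around $\ii$ it is comparable to $e^\ell/(1+e^{2\ell}\vartheta^2)$, where $\ell=\ell(w)$ and $\vartheta$ is the angle between $w$ and $x$. Consequently,
\begin{equation}\label{sph}
\int P(w,\cdot)^\beta\dd\omega\asymp e^{-\beta\ell}\quad(0<\beta<1/2),\qquad \int P(w,\cdot)^{1/2}\dd\omega\asymp(1+\ell)e^{-\ell/2}.
\end{equation}

\begin{lemma}\label{lem:le1}
If \eqref{transm} holds, then $\Lambda\le1$.
\end{lemma}

\begin{proof}
The function $\varphi(\beta)=\limsup_n\frac1n\log\bigl(d^n\,\E e^{-\beta\ell(g_n\cdots g_1\ii)}\bigr)$ is convex on $(0,\infty)$. Since $|g'(x)|=P(g^{-1}\ii,x)$, \eqref{sph} shows that $\varphi(\beta)=\log\Lambda(\beta)$ for $\beta<1/2$. The derivative of $\log\Lambda(\beta)$ vanishes at $1/2$ by symmetry. Convexity therefore gives $\log\Lambda\le\varphi(1)\le0$.
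\end{proof}

\begin{lemma}[Stability]\label{lem:stab}
If $\Lambda\le1$, then the restriction of $d\cQ$ to functions of integral zero has spectral radius less than $1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:T}(i) it suffices to exclude eigenvalues $\sigma$ with $|\sigma|\ge1$. Suppose that $d\cQ h=\sigma h$ and $\int h=0$. Then $|h(y)|\le C/(1+y^2)$. Put
\[
c_w(y)=\frac{y-w}{y-\bar w},\qquad u(w)=\Bigl|\int c_w(y)h(y)\dd y\Bigr|.
\]
The functions $c_w\circ g^{-1}$ and $c_{gw}$ differ by a constant phase, so $u(w)\le d\,\E u(gw)$. Since $\int h=0$,
\[
u(w)\le C\|c_w-c_w(\ii)\|_{L^2(\omega)}=C\bigl(1-|c_w(\ii)|^2\bigr)^{1/2}\le Ce^{-\ell(w)/2}.
\]
On the other hand, $\Phi(w)=\int P(w,\cdot)^{1/2}f_{1/2}\dd\omega$ satisfies $d\,\E\Phi(gw)=\Lambda\Phi(w)$. By \eqref{sph}, $u/\Phi$ tends to zero at infinity.

Suppose that $u/\Phi$ has a positive maximum $M$, attained at $w$. As $Z$ is unbounded, $gw$ leaves any given compact set with positive probability. So $M\Phi(w)\le d\,\E u(gw)<M\Lambda\Phi(w)$, contradicting $\Lambda\le1$. Hence $u=0$, and the same holds for $\bar h$. The Stieltjes transform of $h$ thus vanishes in both half-planes, and $h=0$.
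\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extent}(ii)]
We describe a real solution $p$ at $E$ by the density $\pi$ of $U\gamma/E$, where $\gamma\sim p$. The division by $E$ conjugates $g$ by a dilation, and does not change $\Lambda$ or the spectrum of $\cQ$. The recursion becomes
\[
\pi=\mathcal F_E(\pi):=\sum_{k\ge0}e^{-d}\frac{d^k}{k!}\,\mathcal K_E(\pi^{*k}),
\]
where $\mathcal K_E$ pushes measures forward by $x\mapsto-UE^{-2}/(1+x)$. By \eqref{analytic}, $\mathcal F$ is analytic on $(0,\infty)\times L^1(\R)$. Its derivative in $\pi$ at a solution is $d\cQ$.

Let $\cS\subset(0,\infty)\times L^1(\R)$ be the set of pairs $(E,\pi)$ that come from real solutions. Weak convergence of $p$ implies $L^1$ convergence of $\pi$, since $U$ has a density and $p$ has no atom at $0$. By Lemma~\ref{lem:sol}, $\cS$ is therefore compact over compact sets of energies.

In the present normalization, the law of $g$ depends analytically on $(E,\pi)$ in total variation. On $L^2(\omega)$ the operator $T_{1/2}$ is the average of unitary operators with respect to this law. By Lemma~\ref{lem:T}(iii), $\Lambda$ is continuous on $\cS$ and analytic along analytic curves in $\cS$.

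Let $(E,\pi)\in\cS$ have $\Lambda\le1$. By Lemma~\ref{lem:stab}, for $E'$ near $E$ the map $\mathcal F_{E'}$ is, in an equivalent norm, a contraction on a neighbourhood of $\pi$ in $\{\int\pi'=1\}$. Its unique fixed point there is analytic in $E'$. That fixed point is a probability density, being the limit of the iterates of $\pi$. So near $(E,\pi)$ the set $\cS$ is an analytic graph over the energy.

Let $\cS_1=\{\Lambda=1\}\subset\cS$, and let $I$ be the set of energies of the accumulation points of $\cS_1$. By compactness $I$ is closed in $(0,\infty)$. It is also open, because at an accumulation point $\Lambda$ equals $1$ on the whole local graph. By \eqref{nr}, Lemma~\ref{lem:dec} and \eqref{submult} with $s=1/2$, every real solution has
\[
\Lambda\le\Lambda(1/4)\le CE^{-1/2},
\]
with $C$ independent of $E$. So $I$ omits large energies, and is therefore empty. Hence $\cS_1$ is finite over every compact set of energies.

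Finally, let $E\notin\cD$ lie outside the projection of $\cS_1$. By Lemmas~\ref{lem:trans} and~\ref{lem:le1}, $\mu_{E+\ii\eta}$ converges along a sequence to a real solution $p$ with $\Lambda<1$. Choose $s<1$ with $\Lambda(s/2)<1$. By \eqref{nr} and Lemma~\ref{lem:dec}, $\theta_r(E,p)<1/2$ for some $r$. By Lemma~\ref{lem:sol}, $\sum_km_k(E+\ii\eta,\mu_{E+\ii\eta})$ is bounded along that sequence. Thus $E\in\cL$.
\end{proof}

\appendix
\section{The transfer operator}\label{app}

We prove Lemma~\ref{lem:T}.

\paragraph{Densities.} For $j=1,2$, say that a real random variable has \emph{type $j$} if its law on $\R\setminus\{0\}$ has a density bounded by $C|x|^{-j}$. A sum of $n$ independent variables of type $j$ has type $j$, with the constant multiplied by $n^{j+1}$. Indeed, if the sum equals $x$, then one summand has modulus at least $|x|/n$, and we condition on the others. Poisson sums therefore preserve the type.

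Let $X\ne-E$ be independent of $U$, and put $Y=-U/(E+X)$. Given $X$, the density of $Y$ at $y$ is at most $\varrho(\log|y(E+X)|)/|y|$. From \eqref{analytic} we obtain three facts.
\begin{enumerate}
\item[(a)] The variable $Y$ has type 1.
\item[(b)] If $X$ has type 1, then $Y$ has type 2. On $|E+X|\le E/2$, use that $X$ has a bounded density there and $\E U<\infty$. Elsewhere use $\varrho(u)\le Ce^{-u}$.
\item[(c)] If $X$ has type 2, then $Y$ has a bounded density. On $|X|>2E$, the variable $1/(E+X)$ has a bounded density, and $\E U^{-1}<\infty$. Elsewhere use $\varrho(u)\le Ce^u$.
\end{enumerate}
Applying (a) and (b) to the recursion shows that $U\gamma$, and hence $\Sigma$, has both types. Applying (a), (b), (c) to three successive steps of $y\mapsto-U/(E+\Sigma+y)$ gives the bound on $\cQ^3$ in (i).

\paragraph{Boundedness.} Write $g=\mathsf a\circ\mathsf b$ with the involutions $\mathsf a(x)=Z-x$ and $\mathsf b(x)=U/x$. Then $T_\beta=\mathsf B_\beta\mathsf A_\beta$, where $\mathsf A_\beta$ and $\mathsf B_\beta$ are defined like $T_\beta$. We have $|\mathsf b'|\le U\vee U^{-1}$, and
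\[
\E|\mathsf a'(x)|=\E\frac{1+x^2}{1+(Z-x)^2}\le C,
\]
because $\Sigma$ has type 2. So for $0\le\operatorname{Re}\beta<1$ the weights are uniformly integrable. The three operators are thus bounded on $C(\Sc)$, and analytic in $\beta$ in the open strip. A change of variables shows that the transposes of $\mathsf A_\beta$ and $\mathsf B_\beta$ with respect to $\omega$ are $\mathsf A_{1-\beta}$ and $\mathsf B_{1-\beta}$.

\paragraph{Compactness.} Let $x\in\R\setminus\{0\}$ and $\tilde x\to x$. The laws of $U\tilde x/x$ and $U$ are close in total variation. So we can couple two copies $g,\tilde g$ such that $\tilde g\to g$ in probability and $\P(\tilde g\tilde x=gx)\to1$. Hence $\{T_\beta f:\|f\|_\infty\le1\}$ is equicontinuous at $x$.

For every $x\in\Sc$ we have $g_2g_1x\in\R\setminus\{0\}$ almost surely. So $\{T_\beta^3f:\|f\|_\infty\le1\}$ is equicontinuous on $\Sc$, and $T_\beta^3$ is compact. The operator $\cQ^4$ is a restriction of the dual of $(\mathsf A_0\mathsf B_0)^4=\mathsf A_0T_0^3\mathsf B_0$, so it is compact as well. This completes (i).

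\paragraph{The leading eigenvalue.} As in the proof of Lemma~\ref{lem:R}, the variable $Z$ has support $\R$. So for real $\beta$ the operator $T_\beta^2$ maps nonzero nonnegative functions to strictly positive ones. By the Krein--Rutman theorem, $T_\beta$ has a simple positive eigenvalue with a positive eigenfunction $f_\beta$, and the rest of its spectrum lies in a smaller disc. This eigenvalue is analytic in $\beta$.

Pairing the equation $dT_\beta f_\beta=\Lambda(\beta)f_\beta$ with $\mathsf A_{1-\beta}f_{1-\beta}$ gives $\Lambda(\beta)=\Lambda(1-\beta)$. The Cauchy--Schwarz inequality gives $(T^n_{1/2}1)^2\le T^n_\beta1\cdot T^n_{1-\beta}1$, so $\Lambda(1/2)\le\Lambda(\beta)$. This proves (ii).

For (iii), drop the index $1/2$. The operators $(dT/\Lambda)^n$ converge in norm on $C(\Sc)$ to a projection $\Pi$ of rank one. Their transposes also converge in norm on $C(\Sc)$, since $(\mathsf A\mathsf B)^{n+1}=\mathsf AT^n\mathsf B$. By the Schur test, $(dT/\Lambda)^n\to\Pi$ in norm on $L^2(\omega)$, which proves (iii). \qed

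\end{document}
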